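\documentclass[a4paper,11pt]{amsart}
\usepackage{a4wide,amssymb,bm}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\g}{\bm g}
\newcommand{\e}{\bm e}
\newcommand{\ii}{{\rm i}}
\newcommand{\cv}[1]{\underline{#1}}
\newcommand{\wt}[1]{\widetilde{#1}}
\newcommand{\wh}[1]{\widehat{#1}}
\newcommand{\br}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\Res}{\operatorname{Res}}
\renewcommand{\theenumi}{\alph{enumi}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
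\newtheorem{example}{Example}

\begin{document}

\title[Three-dimensional disorder]{Three-dimensional disorder and point defects in periodic minimal surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct properly embedded minimal surfaces of bounded curvature in $\R^3$ that are disordered in all three directions. At every site of a slightly distorted lattice, they carry a small Costa--Hoffman--Meeks surface of genus $2$ or $4$. The genera can be drawn at random, up to a correction on an arbitrarily small fraction of the sites. Consequently, the number of embedded minimal surfaces of bounded curvature that can be told apart in a ball grows exponentially with the volume of the ball. We also construct point defects, namely minimal surfaces that are asymptotic in every direction to a triply periodic minimal surface, but differ from it by finitely many handles.
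\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}

Triply periodic minimal surfaces (TPMSs) model the interfaces in lipid phases, block copolymers and mesoporous silica. Real samples are not perfectly periodic. Some contain twin boundaries \cite{Han}. Others are disordered throughout, and their relation to aperiodic minimal surfaces is described as unexplored in \cite{Feng}. The mathematical question is how much disorder an exactly minimal, embedded surface can carry. It is not obvious that it can carry much, since any small piece of the surface determines all of it.

Non-periodic examples of infinite genus were constructed by Mazet and Traizet \cite{MaT} and by Morabito and Traizet \cite{MoT}. Following the numerical study \cite{Chen} of twinning, Chen and Traizet \cite{CT} proved that periodic layers of catenoid necks can be stacked in an arbitrary order. In all these works, the free choices are indexed by $\Z$. In particular the surfaces of \cite{CT} are exactly doubly periodic, their defects are entire planes, and a ball of radius $r$ sees only $O(r)$ choices.

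\medskip

In this paper the choices are indexed by $\Z^3$. In crystallographic terms, we construct substitutional alloys. A ball of radius $r$ then sees about $r^3$ choices, which is the largest possible order.

The simplest case is a single impurity in a perfect crystal. Handles have been added to the helicoid \cite{WHW}, to Riemann's examples \cite{HP} and, along a row, to doubly periodic surfaces \cite{MaT,HMR}. To our knowledge, no TPMS was known to admit a point defect of any kind.

\subsection{Mathematical setting}

For $g\ge1$, let $C_g$ be the Costa--Hoffman--Meeks surface of genus $g$ \cite{HM}. It is embedded, with two catenoidal ends and a horizontal planar end between them.

Our surfaces consist of almost horizontal \emph{sheets}, labeled by $\ell\in\frac12\Z$, and of \emph{blocks}, labeled by the \emph{sites} $i=(i_1,i_2,i_3)\in\Z^3$. The block at $i$ is close to $tC_{g_i}$ for a small $t>0$. Its three ends open into the sheets $i_3-\frac12$, $i_3$ and $i_3+\frac12$. Locally, the blocks are arranged like the lattice $L_t\Z^3$, where
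\[
L_t(i)=(2i_1+qi_3,\;Ti_2,\;2t\Lambda i_3),\qquad \Lambda=\log\frac1{10t}.
\]
The constants $T$ (large) and $q$ (close to $1$) are fixed in Section~\ref{sec:construction}.

\subsection{Definitions and main results}

A \emph{pattern} is a family $\g=(g_i)_{i\in\Z^3}$ of positive integers. It is \emph{$N$-periodic} if it is invariant by $N\Z^3$.

\begin{definition}\label{def:realize}
A connected, properly embedded minimal surface $M\subset\R^3$ \emph{realizes} $\g$ at scale $t$ if there are disjoint balls of equal radius, with centers $(x_i)_{i\in\Z^3}$, such that
\begin{itemize}
\item $|L_t^{-1}(x_{i'}-x_i)-(i'-i)|\le1/10$ whenever $|i'-i|=1$;
\item in the $i$-th ball, $M$ is connected of genus $g_i$, with three boundary curves;
\item outside the balls, each component of $M$ is a graph over a horizontal domain.
\end{itemize}
\end{definition}

\begin{theorem}\label{thm:disorder}
Let $\delta>0$. For $t$ small enough, there is a closed, shift-invariant set $\mathcal P\subset\{2,4\}^{\Z^3}$ of patterns, all realized at scale $t$ by surfaces with Gauss curvature $|K|\le Ct^{-2}$, with the following properties.
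\begin{enumerate}
\item For all large $N$, at least $2^{(1-\delta)N^3}$ of the $2^{N^3}$ $N$-periodic patterns are in $\mathcal P$.
\item Let the $g_i\in\{2,4\}$ be independent and identically distributed. There is a shift-invariant coupling of $\g$ with a random pattern $\g'\in\mathcal P$ such that $\PP(g'_i\ne g_i)\le\delta$.
\item There is a set $I\subset\Z^3$ of density at least $\frac12-\delta$ such that every map $I\to\{2,4\}$ extends to a pattern in $\mathcal P$.
\end{enumerate}
\end{theorem}

Say that two surfaces are \emph{$d$-close} in a ball if every point of either surface in the ball is within distance $d$ of the other surface.

\begin{corollary}\label{cor:entropy}
There are $c,d>0$ such that, for all large $r$, there exist $e^{cr^3}$ properly embedded minimal surfaces with $|K|\le1$, no two of which are $d$-close in $B(0,r)$.
\end{corollary}

So embedded minimal surfaces of bounded curvature have positive entropy per unit volume. The exponent $3$ is optimal, because two sets that meet the same cubes of a grid of mesh $d/2$ are $d$-close.

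\begin{theorem}\label{thm:defect}
For $t$ small enough, the constant pattern $2$ is realized by a TPMS $M_t$ of genus five. Each of the following patterns is realized by a surface that is asymptotic to $M_t$, in the sense that outside a compact set it is the normal graph over $M_t$ of a function tending to $0$ at infinity.
\begin{enumerate}
\item The pattern with $g_0=g$ and $g_i=2$ for $i\ne0$. Here $g\ge1$ is arbitrary and $t$ is small depending on $g$.
\item Any pattern equal to $4$ at $n$ sites with mutual distances at least $4n^2$, and to $2$ elsewhere. Here $t$ is small independently of $n$.
\end{enumerate}
\end{theorem}

For $g=3$ and $g=1$, this adds one handle to a TPMS, or removes one.

\begin{remark}
As in \cite{CT}, the construction takes place near a degenerate limit. It says nothing about the cubic P, D and G surfaces. Our surfaces keep an underlying lattice, so they model alloys rather than glasses. We do not know whether every pattern in $\{2,4\}^{\Z^3}$ is realized.
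\end{remark}

The main difficulty is the long range of the interactions. In \cite{CT}, the linearized balancing condition is invertible in $\ell^\infty$. In three dimensions the surface reacts to an impurity like an elastic body. The strain is then a singular integral of the pattern, and such operators are not bounded in $\ell^\infty$. We therefore solve a truncated problem for every periodic pattern, in weighted $\ell^2$ spaces. We then correct a random pattern, scale by scale, until the truncation is nowhere active.

Section~\ref{sec:examples} contains examples. The construction is carried out in Section~\ref{sec:construction}, and the two theorems are proved in Sections~\ref{sec:defects} and~\ref{sec:random}. Two technical ingredients are postponed: the blocks are studied in Section~\ref{sec:blocks} and the linearized problem in Section~\ref{sec:linear}.

\section{Examples}\label{sec:examples}

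\subsection{TPMSs and their defects}

Proposition~\ref{prop:truncated} assigns strains $e_i(\g)$ to every periodic pattern, with estimates in terms of a number $\eta$ that tends to $0$ with $t$. A pattern with values in $\{2,4\}$ belongs to $\mathcal P$ when all its strains are below a fixed threshold. This gives explicit examples.

\begin{example}\label{ex:tpms}
For a constant pattern the strain is constant, of norm at most $\eta$. The surface is invariant by $L_t\Z^3$. Its quotient consists of a torus with two holes, a torus with one hole and a block, so it has genus $g+3$. We obtain TPMSs of genus five and seven.
\end{example}

\begin{example}
Prescribe genera in $\{2,4\}$ arbitrarily in a cube of side $n$, and take genus $2$ outside. The $N$-periodic approximations have strains at most $\eta(1+n^{3/2})$. So the pattern is realized for $t$ small depending on $n$.
\end{example}

\begin{example}
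Take genus $4$ on a coordinate axis or a coordinate plane of $\Z^3$, and genus $2$ elsewhere. The strains of the periodic approximations are invariant along the axis or plane, so Proposition~\ref{prop:truncated}(b) bounds them by $2\eta$. We obtain line defects, and planar defects that may be transverse to the sheets.
\end{example}

\subsection{Historical remarks}

If the middle sheets are deleted and the blocks are replaced by catenoids, $M_t$ becomes a surface close to the oCLP$'$ family in \cite{CT}. The electrostatic interaction between necks is due to Traizet, see \cite{Tr}. Costa--Hoffman--Meeks surfaces were substituted for necks by Hauswirth and Pacard \cite{HP}, who also found the tilting deformation that we compute in Lemma~\ref{lem:coeff}. Lemma~\ref{lem:generating} is a form of the Lagrangian property of P\'erez and Ros \cite{PR}.

Treating a defect as a perturbation of a lattice with square summable strain is standard for atomistic models \cite{EOS}. There the lattice is stable, whereas our second variation is indefinite. Lemma~\ref{lem:multiplier} adapts an argument of Stein \cite{St}. Section~\ref{sec:random} combines sensitivity estimates, as used in stochastic homogenization \cite{GO}, with the resampling idea of Moser and Tardos \cite{MT}.

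\section{Construction}\label{sec:construction}

We allow a fixed finite set of genera, containing $2$ and $4$. The letters $c,C$ denote positive constants independent of $t$, $N$ and the pattern. We write $\R^3=\C\times\R$, fix a H\"older exponent $\alpha\in(0,1)$, and set
\[
\varepsilon=1/10,\qquad \Lambda=\log(\varepsilon/t),\qquad \kappa=\Lambda^{-1/2}.
\]
The \emph{mirror} is the reflection $z\mapsto\bar z$. All auxiliary choices are invariant by the mirror.

\subsection{Blocks}\label{ssec:blocks}

The ends of a block are labeled by $j\in\{-1,0,1\}$ from bottom to top. Besides $g$ and $t$, a block depends on three parameters:
\begin{itemize}
\item logarithmic growths $Q=(Q^j)$ with sum zero, close to $\cv Q=(-1,0,1)$;
\item a triple $a$ of holomorphic functions $a^j(z)=\sum_{n\ge1}a^j_nz^n$, in a given bounded set of $C^{2,\alpha}(|z|\le\varepsilon)$;
\item a rotation angle $\theta$.
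\end{itemize}
Its \emph{flux} is the integral of the outer conormal over its boundary. Its \emph{torque} is the moment of this conormal about the vertical axis. On a circle, $|\partial|$ denotes the operator that multiplies the $n$-th Fourier mode by $|n|$.

\begin{proposition}\label{prop:block}
Let $m=g+1$. For $t$ small there is a family of compact surfaces, the blocks, which is equivariant under the mirror and has the following properties.
\begin{enumerate}
\item A block consists of a core and three minimal ends. The ends are conformally parametrized on $Rt\le|z|\le\varepsilon$ by $(z+\psi^j,\,tu^j)$, where $R$ is a constant,
\[
|\psi^j/z|+|d\psi^j|\le1/100\quad\text{and}\quad u^j=Q^j\log(|z|/t)+O(1).
\]
After rotation by $-\theta$ and scaling by $1/t$, the block converges smoothly to $C_g$ on compact sets as $(t,Q)\to(0,\cv Q)$.
\item On $|z|=\varepsilon$ we have, as $t\to0$,
\[
\psi^j=o(1),\qquad u^j=\Lambda Q^j+h^j+\Re a^j+o(1),\qquad
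n^j:=\varepsilon\,\partial_{|z|}u^j=Q^j+|\partial|\Re a^j+o(1)
\]
in $C^{2,\alpha}$, $C^{2,\alpha}$ and $C^{1,\alpha}$ respectively. The last two error terms have mean zero, and $h^j=O(1)$ is a real number.
\item The torque is
\[
-2\pi m\,t^{m+2}\big(\Im(e^{\ii m\theta}W_m(Q,a))+o(1)\big),
\]
where $W_m$ is a polynomial in the $a^j_n$, $n\le m$, with real coefficients depending smoothly on $Q$.
\item If the horizontal flux and the torque vanish, then the block is minimal.
\end{enumerate}
The estimates in {\rm(b)} and {\rm(c)} also hold for first derivatives in $(Q,a,\theta)$.
\end{proposition}

This is proved in Section~\ref{sec:blocks}.

\subsection{Parameters}

Let $\Gamma=2\Z+\ii T\Z$ and $p_i=2i_1+i_3+\ii Ti_2$. The site $i$ is \emph{attached} to the sheets $i_3+j/2$. Let $\Omega_\ell$ be a copy of $\C$ minus the open disks $D(p_i,\varepsilon)$ of the sites attached to $\ell$. The sheets with $\ell\in\Z$ are called \emph{middle}. The others are called \emph{outer}, and have a hole at every point of $\Gamma_1=\Z+\ii T\Z$. The group $\Z^3$ acts on $\bigsqcup\Omega_\ell$ by $(z,\ell)\mapsto(z+p_i,\ell+i_3)$.

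On each sheet we fix, equivariantly, a smooth partition of unity $(\chi_i)$ indexed by the attached sites. It consists of translates of one compactly supported function, and $\chi_i=1$ on $D(p_i,2\varepsilon)$.

Let $\mathcal G$ be the Green function of $\C/\Gamma$, with $\mathcal G\sim\log|z|$ at $0$. For real $q$ near $1$, the central values are
\[
\cv\Psi=z+(q-1)\sum_i i_3\chi_i,\qquad
\cv u=\begin{cases}0&\text{on }\Omega_k,\\ \big(\mathcal G(\cdot-kq)-\mathcal G(\cdot-(k+1)q)\big)\circ\cv\Psi&\text{on }\Omega_{k+1/2},\end{cases}
\]
for $k\in\Z$. On the sheet $i_3+j/2$ we have, for small $z$,
\begin{equation}\label{eq:central}
\cv u(p_i+z)=j\log|z|+\text{const}+\Re\cv a^j(z),\qquad \cv a^0=0,\quad \cv a^{-1}(z)=-\cv a^1(-z).
\end{equation}

\begin{proposition}\label{prop:pinning}
There are real numbers $q$ arbitrarily close to $1$ for which $W_3(\cv Q,\cv a)\neq0$ and $W_5(\cv Q,\cv a)\ne0$.
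\end{proposition}

This is also proved in Section~\ref{sec:blocks}. It explains the choice of the genera $2$ and $4$. We use such a value of $q$.

The unknowns are displacements $\xi_i\in\C$ and a function $w$ on $\bigsqcup\Omega_\ell$. We put $u=\cv u+w$. For a vector in $\R^3$, let $[\,\cdot\,]$ be its orthogonal projection on the plane of sum zero. We write $[w]_i$ for the projection of the three mean values of $w$ on the circles of the site $i$.

Let $U_i$ be the part of the three sheets attached to $i$ that lies in a fixed large rectangle centered at $p_i$, whose sides avoid the holes. The \emph{strain} at $i$ is
\[
e_i=\Big(dw|_{U_i},\ (\xi_{i'}-\xi_i)_{|i'-i|\le C},\ \kappa[w]_i\Big).
\]
Using the action of $\Z^3$, we see all strains in one space. This is a Banach space $\mathsf E$ if $dw$ is measured in $C^{1,\alpha}$, and a Hilbert space $\mathsf H$ if $dw$ is measured in $L^2$. Neither space depends on $t$. Unless stated otherwise, $\|e_i\|$ is the norm in $\mathsf E$.

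\subsection{Fitting the blocks}\label{ssec:fitting}

The sheet $\ell$ will have height $t(2\Lambda\ell+u)$. Assume that $\|e_i\|\le\rho$, where $\rho$ is a small constant. We ask that the block at $i$, translated vertically, has the same boundary heights as its three sheets. Write $Q=\cv Q+\kappa\wt Q$. By Proposition~\ref{prop:block}(b), the requirement reads
\begin{equation}\label{eq:fit}
\wt Q=\kappa[w]_i+\kappa\big([\cv u]_i-[h]\big),\qquad
\Re a^j+o(1)=u-\text{(mean of $u$)}\quad\text{on the $j$-th circle}.
\end{equation}
If $g_i\in\{2,4\}$ we also ask that the torque vanishes, that is,
\begin{equation}\label{eq:angle}
\Im\big(e^{\ii m\theta}W_m(\cv Q,a)\big)+o(1)=0.
\end{equation}
For other genera we set $\theta=0$.

Since $W_m(\cv Q,\cv a)$ is real and non-zero for $m=3,5$, the Implicit Function Theorem applies. For $\rho$ and then $t$ small, it determines $(\wt Q,a,\theta)$, with $\theta$ near $0$, as a function of $e_i$ with uniformly bounded derivative. As $t\to0$, the pair $(\wt Q,a)$ converges in $C^1$ to an affine function of $e_i$ which does not depend on $g_i$.

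Let $\psi_i$ and $n_i$ be the boundary data of this block on its three circles. Extend $\psi_i$ to the sheets by a fixed linear operator, with support in $D(p_i,2\varepsilon)$. We parametrize the sheet $\ell$ on $\Omega_\ell$ by
\[
\big(\Psi,\ t(2\Lambda\ell+u)\big),\qquad \Psi=\cv\Psi+\sum_i(\chi_i\xi_i+\psi_i).
\]
After translation by a suitable vector $x_i$, the block at $i$ has exactly the same boundary curves as the three corresponding holes.

\subsection{Balancing}

Define
\[
\mathcal L_t(d\Psi,du)=t^{-2}\Big(\sqrt{1+t^2|du\circ d\Psi^{-1}|^2}-1\Big)\det d\Psi .
\]
This is smooth up to $t=0$, where it is half the Dirichlet density. The remaining equation is
\begin{equation}\label{eq:weak}
\sum_\ell\int_{\Omega_\ell}d\mathcal L_t(d\Psi,du)(d\wh\Psi,d\wh w)+\sum_{i,j}\int_0^{2\pi}n_i^j\,\wh w\,d\vartheta=0
\end{equation}
for all compactly supported $(\wh\xi,\wh w)$. Here $\wh\Psi=\sum\chi_i\wh\xi_i$ and $\vartheta$ is the angle on the circles.

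\begin{definition}
A solution $(\xi,w)$ of \eqref{eq:weak} is \emph{admissible} if $\|e_i\|\le\rho$ for all $i$ and all the torques vanish.
\end{definition}

The last condition is automatic at sites of genus $2$ or $4$.

\begin{proposition}\label{prop:minimal}
An admissible solution defines a smooth minimal surface.
\end{proposition}

\begin{proof}
Since $\wh\Psi$ is constant near each hole, the first variation of $\int\det d\Psi$ vanishes. So the first term of \eqref{eq:weak} is $t^{-2}$ times the first variation of the area of the sheets.

Take $\wh\xi=0$. We find that the sheets are minimal, and that along each boundary curve the conormals of the sheet and of the block have opposite vertical components. Both surfaces are almost horizontal there, so the conormals are opposite and the union is smooth. Now take $\wh w=0$ and $\wh\xi$ supported at $i$. We find that the horizontal flux of the block vanishes, so Proposition~\ref{prop:block}(d) applies.
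\end{proof}

If we replace $\mathcal L_t$ by $\mathcal L_0$ and drop the error terms in \eqref{eq:fit} and in Proposition~\ref{prop:block}(b), then \eqref{eq:weak} becomes the Euler--Lagrange equation of the formal energy
\begin{equation}\label{eq:energy}
\mathcal E=\sum_\ell\int_{\Omega_\ell}\mathcal L_0+\sum_{i,j}\int_0^{2\pi}\Big(\frac12u|\partial|u+ju\Big)d\vartheta+\pi\kappa^2\sum_i|[w]_i|^2 .
\end{equation}
Extend $u\circ\Psi^{-1}$ harmonically into the holes. The first two terms of $\mathcal E$ then describe a potential on each plane, created by circles with uniform charge $j$. So $\cv u$ is critical with respect to $w$. The gradient with respect to $\xi_i$ at the central value is $2\pi\sum_jj\,\nabla\Re\cv a^j(0)$, which vanishes by \eqref{eq:central}. Hence $(\xi,w)=0$ is a critical point of $\mathcal E$.

We subtract this identity from \eqref{eq:weak} and split the integrals using $(\chi_i)$. The equation becomes
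\begin{equation}\label{eq:stress}
\sum_i\br{\sigma_{t,g_i}(e_i),\wh e_i}=0 .
\end{equation}
The \emph{stress} $\sigma_{t,g}$ takes values in a fixed Banach space $\mathsf F$, whose elements act as linear forms on $\mathsf H$. An element of $\mathsf F$ consists of a $C^{1,\alpha}$ vector field on $U_0$ vanishing outside the support of $\chi_0$, of three $C^{1,\alpha}$ functions of mean zero on the circles, and of a linear form in the last two components of the strain. The mean values of $n_i$ contribute
\[
2\pi(Q-\cv Q)\cdot[\wh w]_i=2\pi\wt Q\cdot\kappa[\wh w]_i,
\]
which is the reason for the factor $\kappa$ in the strain.

Let $\sigma_0$ be the stress obtained in the same way from $\mathcal E$. It is smooth in $(q,e)$, independent of $t$ and $g$, and $\sigma_0(0)=0$. By Section~\ref{ssec:fitting},
\begin{equation}\label{eq:limit}
\sigma_{t,g}\to\sigma_0\quad\text{in $C^1$ on the ball $\|e\|\le\rho$, as $t\to0$.}
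\end{equation}

\subsection{The truncated problem}

Let $\mathcal H=d\sigma_0(0)$, computed for $q=1$. We now consider $N$-periodic objects, indexed by $\Z_N^3$. For $x\in\Z_N$ let $\br x=1+\operatorname{dist}(x,N\Z)$. Let $B_n$ be the set of sites within sup-distance $n$ of $0$, and put
\[
\beta=0.98,\qquad\gamma(i)=\big(\br{i_1}\br{i_2}\br{i_3}\big)^{-\beta}.
\]
For two sites $i',i''$ we use the weighted norm
\begin{equation}\label{eq:weight}
\|\e\|_\varpi^2=\sum_{i\in\Z_N^3}\varpi(i)^2\|e_i\|^2,\qquad \varpi(i)^2=\frac{\gamma(i-i'')}{\gamma(i-i')} .
\end{equation}
For $i'=i''$ this is the $\ell^2$ norm.

\begin{proposition}\label{prop:linear}
Fix $T$ large enough and let $\kappa$ be small. For every $N$-periodic family $\bm f=(f_i)$ in $\mathsf F$, there is a unique strain $\e=\mathcal S\bm f$ of an $N$-periodic pair $(\xi,w)$ such that $\sum_i\br{\mathcal He_i-f_i,\wh e_i}=0$ for all $(\wh\xi,\wh w)$. Moreover $\|\mathcal S\bm f\|_\varpi\le C_0\|\bm f\|_\varpi$, where $C_0$ is independent of $\kappa$, $N$, $i'$ and $i''$.
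\end{proposition}

This is proved in Section~\ref{sec:linear}. Let $\pi_\rho$ be the radial retraction of $\mathsf E$ on the ball of radius $\rho$, which is $2$-Lipschitz, and let
\[
\mathcal N_g=(\mathcal H-\sigma_{t,g})\circ\pi_\rho .
\]
We choose $q$ close to $1$ as in Proposition~\ref{prop:pinning}, then $\rho$ small, then $t$ small. By \eqref{eq:limit}, we can arrange that every $\mathcal N_g$ has Lipschitz constant at most $1/(2C_0)$. For every $N$-periodic pattern, the equation
\begin{equation}\label{eq:fixed}
\e=\mathcal S\big(\mathcal N_{g_i}(e_i)\big)_i
\end{equation}
then has a unique solution $\e(\g)$. By uniqueness, $\g\mapsto\e(\g)$ commutes with the shifts and the mirror. If $\|e_i(\g)\|\le\rho$ for all $i$, then $\e(\g)$ solves \eqref{eq:stress}.

\begin{proposition}\label{prop:truncated}
There is a number $\eta=\eta(t)\le1$, independent of $N$ and tending to $0$ with $t$, such that:
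\begin{enumerate}
\item $\sum_i\|e_i(\g)\|^2\le\eta^2N^3$.
\item $\sum_i\|e_i(\g)-e_i(\g')\|^2\le\eta^2\,\#\{i:g_i\ne g_i'\}$.
\item If $\g$ and $\g'$ differ only at $i'$, then $\|e_i(\g)-e_i(\g')\|\le\eta\,\gamma(i-i')$.
\item Let $n'\ge2n\ge2$. Assume that $\g=\g'$ on $B_{n'}$, and let $\wt\g,\wt\g'$ be obtained from them by the same modification inside $B_n$. Then
\[
\|e_0(\wt\g)-e_0(\wt\g')\|\le3\|\e(\g)-\e(\g')\|_{\ell^2(B_{n'})}+Cn^3(n')^{\frac12-\beta}.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\eta/(2C_0)$ be the largest of the numbers $\|\mathcal N_g(0)\|$ and $\sup\|\mathcal N_g-\mathcal N_{g'}\|$. It tends to $0$ by \eqref{eq:limit}. The right side of \eqref{eq:fixed} is a $\frac12$-contraction in each norm \eqref{eq:weight}. This gives (a), and also
\[
\|\e(\g)-\e(\g')\|_\varpi^2\le\eta^2\sum_{g_i\ne g'_i}\varpi(i)^2 .
\]
Point (b) follows. So does (c) at the site $i''$, because $\varpi(i')/\varpi(i'')=\gamma(i''-i')$.

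For (d), let $\bm d=\e(\wt\g)-\e(\g)$. It solves $\bm d=\mathcal S\Phi(\bm d)$, where
\[
\Phi_i(\bm d)=\mathcal N_{\wt g_i}(e_i(\g)+d_i)-\mathcal N_{g_i}(e_i(\g)).
\]
Define $\bm d'$ and $\Phi'$ in the same way. Then $\|\bm d-\bm d'\|_{\ell^2}\le2C_0\|\Phi(\bm d')-\Phi'(\bm d')\|_{\ell^2}$. The quantity $C_0\|\Phi_i(\bm d')-\Phi'_i(\bm d')\|$ is at most $\|e_i(\g)-e_i(\g')\|$ inside $B_{n'}$, and at most $\|d'_i\|$ outside. Finally, (c) bounds the $\ell^2$ norm of $\bm d'$ outside $B_{n'}$ by $Cn^3(n')^{1/2-\beta}$.
\end{proof}

\subsection{Embeddedness}\label{ssec:embedded}

\begin{proposition}\label{prop:embedded}
For $\rho$, $|q-1|$ and $t$ small, the surface defined by an admissible solution realizes its pattern, and $|K|\le Ct^{-2}$.
\end{proposition}

\begin{proof}
Let $S_\ell$ be the sheet $\ell$ together with the ends attached to it. It is parametrized on $\C$ minus disjoint disks of radius $Rt$. The differential of the horizontal part of this parametrization is within $1/10$ of the identity, so $S_\ell$ is a graph.

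The oscillation of $u$ over the three components of $U_i$ together is at most $C/\kappa=o(\Lambda)$. Hence, away from the blocks attached to either of them, $S_{\ell+1/2}$ lies above $S_\ell$ at distance $t\Lambda(1+o(1))$. The block at $i$ stays within height $t\Lambda(1+o(1))$ of $x_i$. Over its projection, $S_{i_3\pm1}$ is at height $\pm2t\Lambda(1+o(1))$ relative to $x_i$. The block itself is embedded by Proposition~\ref{prop:block}(a): its ends are ordered by their logarithmic growths where $|z|/t$ is large, and elsewhere it is close to $tC_g$.

So on each vertical line the sheets and cores occur in the order of their labels, and the height increases by about $2t\Lambda$ per unit of $\ell$. The surface is therefore properly embedded. It is clearly connected. The same estimates give the conditions of Definition~\ref{def:realize}, with balls $B(x_i,2Rt)$. The curvature bound follows from the convergence of the cores and from interior estimates for minimal graphs of small slope.
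\end{proof}

Sections~\ref{ssec:blocks} and~\ref{ssec:fitting} are also valid with the exponent $\alpha/2$. By the Arzel\`a--Ascoli Theorem, for fixed $t$, every sequence of admissible solutions normalized by $x_0=0$ has a subsequence that converges locally to an admissible solution, together with the patterns and the surfaces.

We define $\mathcal P$ as the set of patterns in $\{2,4\}^{\Z^3}$ that have an admissible solution. It is closed and shift-invariant.

\section{Convergence to TPMSs}\label{sec:defects}

\begin{proof}[Proof of Theorem~\ref{thm:defect}]
For the constant pattern $2$, all strains are equal to one element $e^*$. It does not depend on $N$, and $\|e^*\|\le\eta$. This gives the TPMS $M_t$, whose genus was computed in Example~\ref{ex:tpms}.

Let $\g$ be a pattern as in the theorem, with $n$ exceptional sites, and let $\g^N$ be obtained by repeating these sites with a large period $N$. Every site is at sup-distance at least $n^2$ from all exceptional sites in $\Z_N^3$ but one. By Proposition~\ref{prop:truncated}(c),
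\[
\|e_i(\g^N)\|\le\eta\,(2+n^{1-2\beta})\le3\eta\le\rho .
\]
In case (a), $\g^N$ is invariant by the mirror. So is the block at $0$, and therefore its torque vanishes. In both cases the solution is admissible.

Let $N\to\infty$ along a subsequence. We obtain an admissible solution for $\g$, and by Proposition~\ref{prop:truncated}(b),
\[
\sum_{i\in\Z^3}\|e_i-e^*\|^2\le n\eta^2 .
\]
For fixed $t$ and adjacent sites of genus $2$, the vector $x_{i'}-x_i$ is a Lipschitz function of $(e_i,e_{i'})$. So $i\mapsto x_i-L_t(i)$ has square summable differences. By the Sobolev inequality on $\Z^3$, it is the sum of a constant and an element of $\ell^6$, hence has a limit at infinity. After one translation, both the positions of the blocks and the strains converge to those of $M_t$ as $|i|\to\infty$. This is the asserted asymptotic behavior.
\end{proof}

\section{Random patterns}\label{sec:random}

In this section, patterns are elements of $\{2,4\}^{\Z_N^3}$ and $X(\g)=\|e_0(\g)\|$. Let $Y=(Y_i)_{i\in\Z^3_N}$ be independent, identically distributed variables with values in a finite set. A random pattern $\g(Y)$ has \emph{range} $r$ if each $g_i$ depends only on the variables in $i+B_r$. It is \emph{stationary} if $Y\mapsto\g(Y)$ commutes with the shifts.

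\subsection{Concentration}

We recall McDiarmid's inequality \cite{McD}. Let $F$ be a function of independent variables, and assume that changing the $k$-th variable changes $F$ by at most $c_k$. Then
\[
\PP(|F-\EE F|>s)\le2\exp\big(-2s^2/\textstyle\sum c_k^2\big).
\]

\begin{lemma}\label{lem:conc}
Let $F$ be a real function of one or two patterns of range $r\le N$. Assume that changing a pattern at $i$ changes $F$ by at most $\gamma(i)$. Let $\overline F$ be the conditional expectation of $F$ given the variables in $B_{r^{3/2}}$. Then
\[
\PP\big(|F-\overline F|>r^{-0.1}\big)\le2\exp(-cr^{0.16}).
\]
\end{lemma}

\begin{proof}
Divide $\Z_N^3$ into boxes with sides comparable to $r$, labeled by integer triples $k$. Changing all the variables in the $k$-th box changes $F$ by at most $Cr^{3(1-\beta)}\prod_\nu(1+|k_\nu|)^{-\beta}$. Over the boxes not contained in $B_{r^{3/2}}$, the squares of these numbers add up to at most
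\[
Cr^{6(1-\beta)}(r^{1/2})^{1-2\beta}=Cr^{-0.36}.
\]
Apply McDiarmid's inequality conditionally, with one variable per box.
\end{proof}

\subsection{Resampling}

\begin{proposition}\label{prop:step}
Let $r$ be larger than a suitable constant, with $r^{25}\le N$. Let $\g$ be stationary of range $r$, with $\PP(X(\g)>s)\le r^{-100}$. Then, after adding independent variables, there is a stationary $\g^*$ of range $r_*=r^{1.6}$ such that
\[
\PP\big(X(\g^*)>s+5r^{-0.1}\big)\le r_*^{-100}\qquad\text{and}\qquad\PP(g^*_0\ne g_0)\le1/r .
\]
\end{proposition}

\begin{proof}
Put $n=r^{3/2}$ and $\tau=r^{-0.1}$. We see $X$ and its conditional expectation $\overline X$ as functions of $Y$. Say that the site $0$ is \emph{flagged} if $\overline X(Y)>s+\tau$, and define flags at other sites by shifting. The flag at $i$ depends only on the variables in $i+B_n$. By Lemma~\ref{lem:conc}, its probability $p$ is at most $2r^{-100}$.

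A flagged site is \emph{selected} if no lexicographically smaller site within sup-distance $2n$ is flagged. This makes sense because $n$ is much smaller than $N$. The cubes $i+B_n$ around the selected sites are disjoint.

Let $Y'$ be an independent copy of $Y$. For a set $S$ of sites, let $Y^S$ be equal to $Y'$ on $S+B_n$ and to $Y$ elsewhere. Let $Y^*=Y^S$ where $S$ is the set of all selected sites. Let $Y^\circ=Y^S$ where $S$ is the set of selected sites in $B_{2r^3}$. The patterns $\g^*=\g(Y^*)$ and $\g^\circ=\g(Y^\circ)$ have range $r+4n\le r_*$ and agree on $B_{r^3}$. The first one is stationary, and
\begin{equation}\label{eq:changed}
\PP(g_0^*\ne g_0)\le Cn^3p\le Cr^{-95.5}.
\end{equation}

If $S$ is a fixed set with disjoint cubes, then $Y^S$ has the law of $Y$ and is independent of the flags on $S$. So for any set $A$ of configurations,
\begin{equation}\label{eq:indep}
\PP(\text{all sites of $S$ are flagged, and }Y^S\in A)=p^{|S|}\,\PP(Y\in A).
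\end{equation}

\emph{Step 1.} We claim that $\PP(\overline X(Y^*)>s+\tau)\le Cn^3p^2$. Let $S$ be the set of selected sites in $B_{2n}$, so that $\overline X(Y^*)=\overline X(Y^S)$. By \eqref{eq:indep}, the non-empty values of $S$ contribute at most $((1+p)^{|B_{2n}|}-1)p\le Cn^3p^2$.

If $S$ is empty and $\overline X(Y^*)>s+\tau$, then $0$ is flagged. The smallest flagged site in $B_{2n}$ is not selected, so some site of $B_{4n}\setminus B_{2n}$ is flagged. That flag is independent of the flag at $0$, and the claim follows.

\emph{Step 2.} Summing \eqref{eq:indep} over $S\subset B_{2r^3}$ gives
\[
\PP(Y^\circ\in A)\le(1+p)^{Cr^9}\PP(Y\in A)\le2\,\PP(Y\in A).
\]
By Lemma~\ref{lem:conc}, except with probability $4\exp(-cr^{0.16})$,
\[
X(\g^\circ)\le\overline X(Y^\circ)+\tau=\overline X(Y^*)+\tau .
\]

\emph{Step 3.} It remains to control the effect of the distant resamplings. Let
\[
D=\max\|e_0(\wt\g^*)-e_0(\wt\g^\circ)\|,
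\]
where the maximum is over all ways of overwriting $\g^*$ and $\g^\circ$ by the same values on $B_{r^3}$. Then $X(\g^*)\le X(\g^\circ)+D$. The function $D$ does not depend on the variables in $B_{r_*^{3/2}}$. By Lemma~\ref{lem:conc} for the range $r_*$, we have $|D-\EE D|\le\tau$ except with probability $2\exp(-cr^{0.16})$.

To estimate $\EE D$, let $n'=r^{30}$. Except with probability $Cr^{-10}$, no site of $B_{2n'}$ is flagged. In that case $\g^\circ=\g$ everywhere and $\g^*=\g$ on $B_{n'}$. By stationarity, Proposition~\ref{prop:truncated}(b) and \eqref{eq:changed},
\[
\EE\|\e(\g^*)-\e(\g)\|^2_{\ell^2(B_{n'})}\le Cr^{-5.5}.
\]
So Proposition~\ref{prop:truncated}(d) gives $D\le3r^{-1}+Cr^{9-14.4}\le\tau$ with probability at least $1/2$. Hence $\EE D\le2\tau$, and $D\le3\tau$ except with probability $2\exp(-cr^{0.16})$.

Altogether $X(\g^*)\le s+5\tau$, except with probability
\[
Cr^{-195.5}+6\exp(-cr^{0.16})\le r^{-160}=r_*^{-100}.\qedhere
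\]
\end{proof}

\subsection{Entropy}

\begin{proof}[Proof of Theorem~\ref{thm:disorder}]
Let $\delta'>0$ be small in terms of $\delta$. Choose $r_0$ so large that Proposition~\ref{prop:step} applies, and that the sequence $r_{k+1}=r_k^{1.6}$ satisfies
\[
5\sum r_k^{-0.1}\le\rho/2\qquad\text{and}\qquad\sum r_k^{-1}\le\delta'.
\]
Let $\g$ have independent, identically distributed entries. By Proposition~\ref{prop:truncated}(a) and stationarity,
\[
\PP(X(\g)>\rho/2)\le4\eta^2/\rho^2\le r_0^{-100}
\]
for $t$ small, independently of $N$.

Apply Proposition~\ref{prop:step} until $r_k^{25}>N$. We obtain a pattern $\g'$, jointly stationary with $\g$, such that $\PP(g'_0\ne g_0)\le\delta'$ and $\PP(X(\g')>\rho)\le N^{-4}$. So $\g'\in\mathcal P$ with probability at least $1-1/N$. Since $\mathcal P$ is closed, any weak limit of these couplings as $N\to\infty$ proves (b).

Now let $\g$ be uniformly distributed. With probability at least $1/4$, it differs from an $N$-periodic element of $\mathcal P$ at no more than $2\delta'N^3$ sites. The number of these elements is therefore at least
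\[
\frac14\,2^{N^3}\Big/\sum_{k\le2\delta'N^3}\binom{N^3}k ,
\]
which proves (a).

Call $I\subset\Z^3$ \emph{free} if it has the extension property in (c). By compactness of $\mathcal P$, a set is free if and only if its finite subsets are. So the free sets form a compact, shift-invariant family. Sauer's lemma \cite{Sa} states that more than $\sum_{k<n'}\binom nk$ binary words of length $n$ take all possible values on some set of $n'$ positions. By (a) with a smaller $\delta$, every large cube thus contains a free set of relative size at least $\frac12-\delta$. Average over its shifts and pass to the limit. We obtain a shift-invariant random free set with $\PP(0\in I)\ge\frac12-\delta$, and (c) follows from the Ergodic Theorem.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:entropy}]
Fix $t$, and let $M,M'$ be defined by admissible solutions with genera $2$ and $4$. We claim that there is $d>0$ with the following property: if $M$ and $M'$ are $d$-close in $B(x_i,1)$, then $M'$ has a block of genus $g_i$ centered within $5Rt$ of $x_i$.

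By the compactness in Section~\ref{ssec:embedded}, it suffices to find such a block within $4Rt$ when the surfaces coincide in this ball. Since $M'\cap B(x_i,2Rt)$ has positive genus, it meets some ball $B(x'_{i'},2Rt)$. The genus of the surface in $B(x_i,7Rt)$ is then both $g_i$ and $g'_{i'}$, which proves the claim.

Normalize $x_0=x'_0=0$, and assume that $M$ and $M'$ are $d$-close in $B(0,CN)$ with $C$ large. Note that $Rt\,\|L_t^{-1}\|=O(1/\Lambda)$. Moving from a site to its neighbors, the first condition of Definition~\ref{def:realize} shows that matching blocks have the same label. So the two patterns agree on a cube of side $N$. We conclude by Theorem~\ref{thm:disorder}(a) and scaling.
\end{proof}

\section{The blocks}\label{sec:blocks}

In this section we prove Propositions~\ref{prop:block} and~\ref{prop:pinning}. We scale $C_g$ so that its logarithmic growths are $\cv Q$, and let $\nu$ be its normal. It is invariant by the mirror and by the rotation of order $m=g+1$ about the vertical axis. For odd $m$, it is also invariant by the inversion $X\mapsto-X$. We use the following result of Nayatani \cite{Na}, extended to $g\ge38$ by Morabito \cite{Mo}.

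\begin{theorem}\label{thm:nullity}
The bounded Jacobi fields on $C_g$ form a space of dimension four. It is spanned by the fields $J_1,\dots,J_4$ of the three translations and of the rotation about the vertical axis.
\end{theorem}

\subsection{Ends}

We describe the ends by Laurent series. This reduces the construction to a problem on a fixed compact surface. Consider
\[
f(v)=Q\log v+h+a(v)+b(v),\qquad a=\sum_{n\ge1}a_nv^n,\quad b=\sum_{n\ge1}b_nv^{-n},
\]
with $Q,h$ real, on an annulus with inner radius $R$ where $|f'|$ is small. There are a unique small $\mu\in\C$ and a unique series $B=\sum_{n\ne0}B_nv^n$ such that
\begin{equation}\label{eq:B}
\frac{f'^2}{4(1+\mu/v)}=-\frac{\bar\mu}v+B' .
\end{equation}
Indeed, equating the residues on $|v|=R$ gives a contraction for $\mu$. The map
\[
X_f=(Z,\Re f),\qquad Z=v+2\mu\log|v|-\overline{B(v)},
\]
is harmonic, and \eqref{eq:B} says that it is conformal. So it is a minimal annulus. Its vertical flux is $2\pi Q$.

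Its torque is $\int_0^{2\pi}\Im(\bar Z\,|v|\partial_{|v|}Z)\,d\vartheta$. Only the first Fourier mode of $Z$ contributes, and the result is $-4\pi\Im B_{-1}$. Multiplying \eqref{eq:B} by $v+\mu$ and taking residues gives $-B_{-1}=\frac14\Res(vf'^2)+|\mu|^2$. Hence the torque is exactly
\begin{equation}\label{eq:torque}
-2\pi\sum_{n\ge1}n^2\Im(a_nb_n).
\end{equation}

Each end of $C_g$ has this form on $|v|\ge R$, with $a=0$ and $\mu=0$. To see this, take the holomorphic part of $Z$ as the coordinate $v$. By symmetry, $b_n=0$ unless $m$ divides $n$.

\subsection{Existence}

Fix $R$ large, and let $\Sigma$ be $C_g$ minus the three ends $|v|>R$. The data are $Q$, with sum zero and near $\cv Q$, and three small bounded holomorphic functions $a^j$ on $|v|<2R$ with $a^j(0)=0$. The unknowns are the $h^j$, the $b^j$ (of class $C^{2,\alpha}$ on $|v|\ge R$), a function $\phi\in C^{2,\alpha}(\Sigma)$ vanishing on $\partial\Sigma$, and $\lambda\in\R^4$.

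Extend the displacements from $\partial\Sigma$ to the curves $X_{f^j}(|v|=R)$ by a fixed linear operator, with support in a collar. The \emph{core} is obtained by displacing $\Sigma$ by this extension plus $\phi\nu$. Let $\chi\ge0$ be a non-zero smooth function on $\Sigma$, supported away from the collar. All choices respect the symmetries of $C_g$. We impose the following equations:
\begin{itemize}
\item the $L^2(\Sigma)$-gradient of the area of the core with respect to $\phi$ equals $\sum_l\lambda_l\chi J_l$;
\item $\int_\Sigma\chi J_l\phi=0$ for $l=1,\dots,4$;
\item the angle between the core and the ends vanishes along $\partial\Sigma$.
\end{itemize}

\begin{lemma}\label{lem:core}
These equations have a unique solution near $C_g$. It depends smoothly and equivariantly on $(Q,a)$. If the horizontal flux and the torque vanish, then $\lambda=0$ and the surface is minimal.
\end{lemma}

\begin{proof}
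A variation of $(h,b,\phi)$ at $C_g$ has a continuous normal component $J$, which is a bounded Jacobi field on each end. On $|v|=R$ we have $\pm J=\delta h+\Re\delta b$, up to a relative error $O(1/R)$ in the scaled $C^{2,\alpha}$ norm. So $J|_\Sigma$ is arbitrary and determines the variation. Moreover, bounded Jacobi fields on an end are determined by their boundary values, since $|\nu_3|$ is a Jacobi field close to $1$.

The linearized problem therefore asks for a bounded function $J$ on $C_g$ with prescribed Jacobi operator modulo the $\chi J_l$, prescribed jump of the normal derivative along $\partial\Sigma$, and prescribed integrals $\int\chi J_lJ$. By conformal invariance, this is a self-adjoint elliptic problem on the compactification of $C_g$. The matrix $(\int\chi J_lJ_{l'})$ is invertible by unique continuation. By Theorem~\ref{thm:nullity} and the Fredholm alternative, the problem is uniquely solvable. So the Implicit Function Theorem applies.

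The vertical flux is $2\pi\sum Q^j=0$. If the horizontal flux and the torque also vanish, the first variation formula for the four Killing fields gives $A\lambda=0$, with $A$ close to the above matrix. Hence $\lambda=0$.
\end{proof}

\begin{lemma}\label{lem:generating}
There is a smooth real function $\mathcal W(Q,a)$, invariant by the mirror and the rotation of order $m$, whose differential in $a$ is $\sum_{j,n}n\Re(b^j_n\,da^j_n)$.
\end{lemma}

\begin{proof}
Fix $Q$ and differentiate the area of the core. The interior term vanishes by the first two equations. Each end contributes
\[
\int_{|v|=R}\br{R\,\partial_{|v|}X_f,\ \delta X_f}\,d\vartheta .
\]
Expand this in Fourier series. Each mode of $Z$ involves only one variable coefficient, $\mu$ or some $B_n$, and contributes an exact form. The height contributes
\[
2\pi Q\,dh+\pi\sum n\Re(a_n\,db_n-b_n\,da_n),
\]
which is $-2\pi\sum n\Re(b_n\,da_n)$ up to an exact form. So the form in the statement is exact. Its primitive that vanishes at $a=0$ is invariant.
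\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:block}]
Let $s=te^{\ii\theta}$ and apply Lemma~\ref{lem:core} to the data $v\mapsto a^j(sv)$. These data are $O(t)$ and depend smoothly on $(s,a)$, including at $s=0$. The ends extend to $|v|\le\varepsilon/t$, with $|f'|\le C/|v|$. The block is obtained by scaling by $t$ and rotating by $\theta$. We put $z=sv$. Points (a) and (d) follow.

On $|z|=\varepsilon$, the function $b^j(z/s)$ has mean zero and is $O(t)$ with its derivatives. Moreover $\psi=s(2\mu\log|v|-\overline B)$ is $O(t\Lambda)$, as one sees by writing \eqref{eq:B} in the variable $z$. In this variable $a$ is not composed with the rotation, so the estimates persist after differentiation in $(Q,a,\theta)$. This proves (b).

By \eqref{eq:torque} and Lemma~\ref{lem:generating}, the torque of the block is $2\pi t^2\,\partial_\theta\mathcal W(Q,a(s\,\cdot))$. The smooth function $s\mapsto\mathcal W(Q,a(s\,\cdot))$ is invariant by $s\mapsto e^{2\pi\ii/m}s$. Its Taylor expansion therefore reads
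\[
\mathcal W(Q,a(s\,\cdot))=(\text{polynomial in }|s|^2)+\Re\big(s^mW_m(Q,a)\big)+O(|s|^{m+1}).
\]
Here $W_m$ is a homogeneous polynomial of weight $m$, where $a^j_n$ has weight $n$. Its coefficients are real by the mirror symmetry. This proves (c).
\end{proof}

\subsection{Non-degeneracy of the torque}

We now take $Q=\cv Q$. By Lemma~\ref{lem:generating}, the coefficient of $a^j_m$ in $W_m$ is $mb^j_m$, and the coefficient of $a^{j'}_1a^j_4$ in $W_5$ is $4\,\partial b^j_4/\partial a^{j'}_1$. Both are evaluated at $a=0$. By the rotational symmetry, the last derivative is complex linear.

\begin{lemma}\label{lem:coeff}\leavevmode
\begin{enumerate}
\item For $m=3$ we have $b_3^1=b_3^{-1}\ne0$.
\item For $m=5$, the variation $\delta a^{\pm1}=v$, $\delta a^0=0$ gives $\delta b_4^1=-\delta b_4^{-1}\ne0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The equalities follow from the inversion, which replaces $f^j(v)$ by $-f^{-j}(-v)$. Up to similarity, $C_g$ is parametrized by
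\begin{equation}\label{eq:weier}
\Big(\frac12\overline{\int y^{-1}\omega}-\frac12\int y\,\omega,\ \Re\int\omega\Big),\qquad \omega=\frac{dx}{x^2-1},
\end{equation}
on the curve $y^m=c^mx^{m-1}(x^2-1)$, for a suitable $c>0$ \cite{HM,Na}. The catenoidal ends are $x=\pm1$ and the planar end is $x=\infty$. Near $x=1$, the coordinate $\bar v$ is proportional to $\int y^{-1}\omega$.

(a) Let $x=1+\zeta$. Then $y^{-1}\omega$ is proportional to $\zeta^{-4/3}(1-\frac43\zeta+\cdots)\,d\zeta$. So, up to constants and $O(|\zeta|^2)$,
\[
\log|v|=-\tfrac13\log|\zeta|+\tfrac23\Re\zeta,\qquad \pm\Re f=-\tfrac13\log|\zeta|+\tfrac16\Re\zeta .
\]
The difference is exactly of order $|v|^{-3}$, hence $b_3\ne0$.

(b) Consider a Jacobi field on $C_4$ which is given on each end by a variation of $f$. It differs from the derivative of the solution of Lemma~\ref{lem:core}, with the same $\delta a$, by a bounded function whose Jacobi operator lies in the span of the $\chi J_l$. Such a function is a combination of the $J_l$.

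The $J_l$ change $f$ only by powers $v^{-5k}$ and $v^{-1-5k}$. An infinitesimal rotation about a horizontal axis adds $v-B$ to $f$, and $-f/2$ to the holomorphic part of $Z$. After restoring the coordinate $v$, it changes $f$ by $v$ plus powers $v^{-1-5k}$, on all three ends. So none of these fields changes $b_4$.

It therefore suffices to find a Jacobi field $J$ with the following behavior. At the planar end, $J=\Re(c_1v)+O(1)$. At the catenoidal ends, $J$ is bounded. At one of them, after subtracting a translation field, it is exactly of order $|v|^{-4}$.

We follow the method of Montiel and Ros \cite{MR}. If \eqref{eq:weier} remains single valued when $\omega$ is replaced by a meromorphic form $\omega'$, the support function $J=\br{X',\nu}$ of the resulting map $X'$ is a Jacobi field away from the poles. Let
\[
\varphi=\frac{y\,\omega}{dy}=\frac{5x}{6x^2-4},\qquad \omega'=y\,d\varphi+y^{-1}d(D\varphi+Ex),\qquad D,E\in\R .
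\]
Modulo exact meromorphic forms, integration by parts gives
\begin{equation}\label{eq:cohom}
y^kd\varphi\equiv-k\,y^k\omega,\qquad y^kdx\equiv-\frac{2k}{5+6k}\,y^k\omega .
\end{equation}

For $k=\pm1,\pm2$, the forms $y^k\omega$ have no residues, by the symmetry of order five. Consider the cycle lying over $[0,1]$ on the sheets $\arg y=\pm\pi/5$. Its images by this symmetry and by $(x,y)\mapsto(-x,y)$ generate the homology. The period of $y^k\omega$ on it is $\ii\sin(\pi k/5)\,c^kI_k$, where $I_k={\rm B}(\frac12+\frac{2k}5,\frac k5)$ is a value of Euler's Beta function. Numerically,
\[
I_1\approx5.157,\qquad I_{-1}\approx5.182,\qquad I_2\approx2.191,\qquad I_{-2}\approx-3.769 .
\]
The period condition of $C_4$ is $c^2=I_{-1}/I_1$. So on every cycle,
\[
\overline{\oint y^{-1}\omega}=\oint y\,\omega,\qquad\overline{\oint y^{-2}\omega}=\varrho\oint y^2\omega,\qquad \varrho=\frac{I_{-2}I_1^2}{I_2I_{-1}^2}\approx-1.70 .
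\]
By \eqref{eq:cohom}, $X'$ is single valued if $D-2E=1$ and $\varrho(2D-\frac47E)=-2$. We solve these equations, with $E=-\frac7{12}(1+1/\varrho)$.

We now check the singular points, using a local coordinate $\zeta$. Where $6x^2=4$, the map $X'$ has a simple pole tangent to the surface and $d\nu=0$, so $J$ is bounded. At $x=0$, the form $\omega'$ is regular, $y=O(\zeta^4)$, and the horizontal part of $X'$ is $O(\zeta^{-3})$. So $J$ is bounded there too. These singularities are removable. At $x=\infty$, $y$ has a pole of order six and $\omega'$ has a double pole, which gives $J=\Re(c_1v)+O(1)$.

At $x=\pm1$, $y$ is a local coordinate and
\[
\omega'=c_2\big(D\varphi'(1)+E\big)y^3dy+O(y^5)\,dy,\qquad c_2\in\R\setminus\{0\}.
\]
Hence $J$ is a translation field plus $\frac{c_2}{12}(D\varphi'(1)+E)\Re y^4+O(|y|^6)$. Finally $\varphi'(1)=-25/2$, so
\[
D\varphi'(1)+E=\frac32+\frac{14}\varrho\approx-6.7\ne0 .\qedhere
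\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:pinning}]
Let $\zeta$, $\wp$ and $\mathsf g_2$ now denote the Weierstrass functions and invariant of $\Gamma$. As $\Gamma$ is rectangular, $\mathsf g_2\neq0$. Put $G(q)=\zeta(q)-\zeta(1)q$; for real $q$, this is the Hecke form used in \cite{CT}. We have
\[
(\cv a^1)'(z)=\zeta(z)-\frac1z+\zeta(q-z)-\zeta(1)q
=G+\wp\,z-\frac{\wp'}2z^2+\Big(\wp^2-\frac{\mathsf g_2}{10}\Big)z^3+\cdots,
\]
where the coefficients are evaluated at $q$. So $W_m(\cv Q,\cv a)=\sum_kE_k(q)G(q)^k$, with elliptic functions $E_k$.

Suppose that this vanishes on an interval, hence for all complex $q$. The function $G$ is not elliptic, since it has one simple pole per cell. So it changes by a non-zero constant under $q\mapsto q+\ii T$. It follows that every $E_k$ vanishes identically.

By \eqref{eq:central}, $\cv a^{-1}_n=(-1)^{n+1}\cv a^1_n$. For $m=3$, Lemma~\ref{lem:coeff}(a) shows that $E_0$ is a non-zero multiple of $\wp'$. For $m=5$, Lemma~\ref{lem:coeff}(b) shows that $E_1=c_3(\wp^2-\mathsf g_2/10)+c_4\wp^2$ with $c_3\ne0$. Neither function vanishes identically. So the zeros of $W_3(\cv Q,\cv a)W_5(\cv Q,\cv a)$ are isolated.
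\end{proof}

\section{The linearized problem}\label{sec:linear}

In this section $q=1$, and we prove Proposition~\ref{prop:linear}. The form $\mathcal B=\sum_i\br{\mathcal He_i,\wh e_i}$ is the Hessian of \eqref{eq:energy}, and $\mathcal H$ extends to a bounded form on $\mathsf H$. We see $\xi_i$ as a vector in $\R^2$, with basis $\mathsf e_1,\mathsf e_2$, and we complexify. For quasi-periodic fields, norms and quadratic forms are taken per cell.

\subsection{One sheet}

Let $\mathcal B_0(\xi,w)$ be the contribution of the sheet $1/2$ to the Hessian of the first two terms of \eqref{eq:energy}. The hole at $p=n+\ii Tl\in\Gamma_1$ has charge $(-1)^n$, and $\cv u(z+p)=(-1)^n\cv u(z)$. So $\mathcal B_0$ splits into Bloch waves. A displacement proportional to $x_p=e^{\ii(n\phi_1+l\phi_2)}$ interacts only with functions $w$ such that
\begin{equation}\label{eq:bloch}
w(z+p)=(-1)^nx_p\,w(z).
\end{equation}
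The following lemma says that the sheet is stable for displacements along the rows, and unstable for displacements across them.

\begin{lemma}\label{lem:sheet}
Fix $T$ large enough. For all $\phi\in[-\pi,\pi]^2$:
\begin{enumerate}
\item $\mathcal B_0(x\mathsf e_1,w)\ge c(|\phi|^2+\|dw\|_{L^2}^2)$ for every $w$ satisfying \eqref{eq:bloch};
\item there is $w$ satisfying \eqref{eq:bloch}, with $\|w\|_{H^1}\le C|\phi|$ and $\mathcal B_0(x\mathsf e_2,w)\le-c|\phi|^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $\nu=1,2$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:garding}
\mathcal B_0(x\mathsf e_\nu,w)\ge\tfrac12\|dw\|_{L^2}^2-C|\phi|^2 .
\end{equation}
Let $D_\nu(\phi)$ be the minimum of the left side over $w$. We compute it when $\phi/\pi$ is rational.

Then $x$ is periodic for a rectangular sublattice $\Gamma'\subset\Gamma$, with Green function $\mathcal G'$. For real $\Gamma'$-periodic displacements, the minimum of the energy over $w$ is, up to a constant,
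\[
\pi\sum_{p\ne p'\in\Gamma_1/\Gamma'}(-1)^{n-n'}\,\mathcal G'(p+\xi_p-p'-\xi_{p'}),
\]
since uniformly charged circles interact like points. Summing along rows first, we have
\[
\partial_1^2\mathcal G'=-\Re\sum_{p\in\Gamma'}(z+p)^{-2},\qquad\partial_2^2\mathcal G'=-\partial_1^2\mathcal G'-\frac{2\pi}{\operatorname{area}(\C/\Gamma')}.
\]
The constant term contributes a multiple of $|\sum(-1)^nx_p|^2$ to the Hessian. We obtain
\[
D_1=2\pi S,\qquad D_2=\begin{cases}-2\pi S&\text{if }\phi\ne(\pm\pi,0),\\-2\pi S+4\pi^2/T&\text{if }\phi=(\pm\pi,0),\end{cases}
\]
where
\[
S(\phi)=-\sum_{p\in\Gamma_1\setminus\{0\}}(-1)^n\big(1-\cos(n\phi_1+l\phi_2)\big)\Re p^{-2}.
\]
The row $l=0$ contributes $\phi_1^2/2$. For the other rows we differentiate the identity $\sum_n(-1)^ne^{\ii n\phi_1}/(n+z)=\pi e^{-\ii\phi_1z}/\sin\pi z$, which holds for $|\phi_1|<\pi$. The differentiated identity extends to $|\phi_1|=\pi$ by continuity. This gives
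\[
S=\frac{\phi_1^2}2+2\pi\sum_{l\ge1}\big(H(0,lT)-H(\phi_1,lT)\cos l\phi_2\big),\qquad H(\phi_1,y)=-\partial_y\frac{\cosh\phi_1y}{\sinh\pi y}.
\]
We have $H(0,y)>0$. With $b=\pi-|\phi_1|$, we also have for $y\ge1$
\[
|H(\phi_1,y)-H(0,y)|\le C_1\phi_1^2\,(e^{-y}+be^{-by}),
\]
where $C_1$ is an absolute constant. The sum of these errors over $y=lT$ is at most $2C_1\phi_1^2/T$. So for $T$ large,
\[
S\ge\phi_1^2/4+2\pi H(0,T)(1-\cos\phi_2)\ge c|\phi|^2\qquad\text{and}\qquad D_2(\pm\pi,0)<0 .
\]

With \eqref{eq:garding}, this proves (a) for rational $\phi/\pi$, hence for all $\phi$ by continuity.

For (b) near $(\pm\pi,0)$, multiply a periodic minimizer at that point by the plane wave required by \eqref{eq:bloch}. The form stays negative by continuity. Away from these points, take the minimizer. There the multipliers in \eqref{eq:bloch} stay away from the trivial ones, so the minimizer depends continuously on $\phi$ and satisfies $\|w\|_{H^1}\le C\|dw\|_{L^2}$. By \eqref{eq:garding}, this is at most $C|\phi|$.
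\end{proof}

\subsection{The symbol}

For $k\in[-\pi,\pi]^3$, let $V_k$ be the space of pairs $v=(\xi,w)$, with $w$ locally in $H^1$, that are multiplied by $e^{\ii k\cdot i}$ under the action of $i\in\Z^3$. For $k=0$ we take the quotient by constants. We use the norm $\|v\|=\|e_0\|_{\mathsf H}$.

\begin{lemma}\label{lem:infsup}
For $\kappa$ small, $\mathcal B$ is invertible on $V_k$, uniformly in $k$ and $\kappa$.
\end{lemma}

\begin{proof}
The form $\mathcal B$ is the sum of three terms: $\mathcal B_0$, a term at least $\|dw\|^2_{L^2}$ from the middle sheet, and $2\pi\kappa^2|[w]_0|^2$. On the sheet $1/2$, each component of $\xi$ is a sum of two orthogonal Bloch waves for $\Gamma_1$. The differences of $\xi$ between neighboring holes of this sheet have norm comparable to $|k||\xi_0|$.

Let $V^+$ be the subspace where $\xi$ is parallel to $\mathsf e_1$. By Lemma~\ref{lem:sheet}(a), $\mathcal B(v,v)\ge c\|v\|^2$ on $V^+$. If $k=0$, then $V^+=V_0$ and we are done.

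Otherwise take $\xi_0=\mathsf e_2$. Let $w$ be given by Lemma~\ref{lem:sheet}(b) on the outer sheets, and let $w=0$ on the middle ones. This pair spans a complement $V^-$ of $V^+$. The middle sheets contribute nothing, since $\cv u=0$ there. So on $V^-$,
\[
\mathcal B(v,v)\le(-c+C\kappa^2)\|v\|^2 .
\]
For $v=v^++v^-$ and $\kappa$ small, we obtain
\[
\Re\mathcal B(v,v^+-v^-)=\mathcal B(v^+,v^+)-\mathcal B(v^-,v^-)\ge c\,\|v\|\,\|v^+-v^-\| .
\]
Since $\mathcal B$ is Hermitian, the lemma follows.
\end{proof}

Hence $\mathcal S$ exists. It is a Fourier multiplier on $\ell^2(\Z_N^3;\mathsf H)$, with a $2\pi$-periodic, uniformly bounded symbol $P(k)$.

\begin{lemma}\label{lem:symbol}
The symbol is smooth for $k\ne0$. For every multi-index $\bm n$ we have $\|k^{\bm n}\partial^{\bm n}P(k)\|\le C_{\bm n}$, uniformly in $\kappa$.
\end{lemma}

\begin{proof}
On the sheets $0$ and $1/2$, write $w=e^{\ii(k_1\Re z/2+k_2\Im z/T)}\wt w$, with $\wt w$ periodic. The strain $e_0$ is the image of $(\xi_0,\wt w)$ by an operator $A(k)$, which is smooth in $k$, and
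\begin{equation}\label{eq:P}
P=A(A^*\mathcal HA)^{-1}A^* .
\end{equation}
The Poincar\'e inequality on the components of $U_0$ gives
\[
C\|e_0\|_{\mathsf H}\ge|k||\xi_0|+\|d\wt w\|_{L^2}+\big(|k_1|+|k_2|+\kappa|k_3|\big)\|\wt w\|_{L^2}.
\]
For the last term, observe that the means of $w$ on the top and bottom circles differ by the factor $e^{\ii k_3}$, up to $O(\|dw\|_{L^2})$, and that $\kappa[w]_0$ controls $\kappa$ times the differences of the three means.

Every derivative of $A(k)(\xi_0,\wt w)$ is bounded by $C(|\xi_0|+\|\wt w\|_{H^1})$. If only $k_3$ is differentiated, the bound improves to $C(|\xi_0|+\|dw\|_{L^2}+\kappa\|\wt w\|_{L^2})$. Hence
\[
\|k^{\bm n}\partial^{\bm n}A(k)v\|\le C_{\bm n}\|A(k)v\| .
\]
Now differentiate \eqref{eq:P} by the Leibniz rule and distribute the powers of $k$ among the factors. For the norm $\|A(k)\cdot\|$ and its dual, each factor is bounded, by the last inequality or by Lemma~\ref{lem:infsup}.
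\end{proof}

\subsection{Weighted estimates}

\begin{lemma}\label{lem:multiplier}
Let $P$ be a $2\pi$-periodic function of one variable, with values in the bounded operators of a Hilbert space, and of class $C^2$ outside $2\pi\Z$. Assume that $\|P(0)\|\le1$, and that $\|k^nP^{(n)}(k)\|\le1$ for $0<|k|\le\pi$ and $n\le2$. Let $0<b<1/2$ and
\[
\varpi(x)=\br{x-x'}^b\br{x-x''}^{-b}.
\]
Then the multiplier $P$ on $\Z_N$ is bounded for the norm $\|\varpi f\|_{\ell^2}$, by a constant depending only on $b$.
\end{lemma}

\begin{proof}
The multiplier is bounded on $\ell^2$ by Plancherel's Theorem. Its kernel satisfies $\|\mathcal K(x)\|\le C/\br x$. To see this, cut $P$ smoothly at $|k|\approx1/\br x$, estimate the low frequencies trivially, and sum by parts twice for the others.

It remains to bound on $\ell^2$ the scalar kernel $|\varpi(x)/\varpi(y)-1|/\br{x-y}$. We have
\[
\Big|\frac{\br{x-x'}^b}{\br{y-x'}^b}-1\Big|\le\frac{\br{x-y}^b}{\br{y-x'}^b},\qquad
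\Big|\frac{\br{y-x''}^b}{\br{x-x''}^b}-1\Big|\le\frac{\br{x-y}^b}{\br{x-x''}^b}.
\]
Let $K_{x'}(x,y)=\br{x-y}^{b-1}\br{y-x'}^{-b}$. Since $\br{x-y}^{2b-1}\le\sum_z\br{x-z}^{b-1}\br{z-y}^{b-1}$, our kernel is dominated by that of $K_{x'}+K_{x''}^*+K_{x''}^*K_{x'}$.

Finally, $K_0$ is bounded by Schur's test. Indeed, as $b<1/2$,
\[
\sum_yK_0(x,y)\br y^{-1/2}\le C\br x^{-1/2},\qquad\sum_xK_0(x,y)\br x^{-1/2}\le C\br y^{-1/2},
\]
uniformly in $N$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:linear}]
The weight \eqref{eq:weight} is a product of three weights as in Lemma~\ref{lem:multiplier}, with $b=\beta/2$. Apply that lemma in the variable $k_1$ to the symbols $k_2^{n_2}k_3^{n_3}\partial_2^{n_2}\partial_3^{n_3}P$, for $n_2,n_3\le2$. This is possible by Lemma~\ref{lem:symbol}. We obtain symbols in $(k_2,k_3)$ which act on the weighted space in $i_1$, again a Hilbert space, and satisfy the same bounds. Repeat in $k_2$ and then in $k_3$. This proves the estimate, with the strains measured in $\mathsf H$.

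On each sheet, extend $w$ harmonically into the holes. Then $\Delta w$ is the sum of a piecewise $C^{0,\alpha}$ function and of $C^{1,\alpha}$ densities on the circles. These are locally bounded in terms of $\bm f$, the differences of $\xi$, and the $\kappa[w]_i$. Schauder estimates for Newtonian and single layer potentials give
\[
\|e_i\|_{\mathsf E}\le C\sum_{|\iota-i|\le C}\big(\|e_\iota\|_{\mathsf H}+\|f_\iota\|_{\mathsf F}\big).
\]
The weights at neighboring sites are uniformly comparable, so the proposition follows.
\end{proof}

\end{document}
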